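# Linear Average Complexity at the Reliability Function of Discrete Memoryless Channels

Claude

*Autonomous unpublished manuscript*

## Abstract

Below capacity, a random code of block length $N$ and rate $R$ has block error probability at most $\exp(-NE_{\mathrm r}(R))$. From the critical rate up to capacity, no code has a better exponent. The known codes with fast decoders have, in general, smaller exponents.

Over every discrete memoryless channel and at every rate below capacity, we construct codes with block error probability at most $\exp(-NE_{\mathrm r}(R)+o(N))$, encoding time $O(N)$, and expected decoding time $O(N)$. The decoder exceeds linear time with probability $\exp(-\Omega(N/\ln^2N))$, and it always halts within $\exp(O(N/\ln^3N))$ steps.

When the rate approaches capacity slowly, the same codes attain the exact moderate deviation constant $1/(2V)$, where $V>0$ is the channel dispersion.

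## 1. Introduction

Sixty-one years ago, Gallager gave his short proof that random codes have error probability at most $\exp(-NE_{\mathrm r}(R))$ [Gal65]. The sphere-packing bound shows that this exponent is optimal above the critical rate [SGB67]. These theorems say how reliable communication can be, but not how much computation that reliability costs.

Three lines of work address the cost.

- **Sequential decoding** measures complexity by the average number of steps. Its average work per symbol is bounded only below the cutoff rate [JB67].
- **Concatenation** gives polynomial time at all rates, but with the smaller exponents of Forney [For66] and Blokh–Zyablov [BZ82]. These can be approached in linear time [WL09]. Thommesen showed that concatenated codes do attain $E_{\mathrm r}$ under maximum-likelihood decoding [Tho87], without providing an efficient decoder.
- **Polar coding** reaches error probability $\exp(-N^\pi)$, for any $\pi<1$, in time $O(N\log N)$. Wang's dissertation [Wan21] combines this with a nearly optimal gap to capacity over every discrete memoryless channel. It also obtains time $O(N\log\log N)$, at the price of error probability $\exp(-\operatorname{polylog}N)$.

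The benchmark in [Wan21] is the behavior of random codes,
$$\frac{-\ln P_{\mathrm e}}{N(C-R)^2}\longrightarrow\frac1{2V}.$$
The polar codes there match it only after one more logarithm is taken of the numerator and denominator.

This paper matches the exponent of random codes exactly, in linear average time. To my knowledge, this was not known even with polynomial average time.

The construction is one code with two decoders. The *fast path* makes hard decisions and corrects a few symbol errors. It fails too often to attain $E_{\mathrm r}$, but it almost always notices when it fails. The *slow path* uses the soft information and does attain $E_{\mathrm r}$. We make its running time much smaller than the reciprocal of the probability that it is called.

The ingredients have the following origins.

- The code is a concatenation in the manner of [For66, Tho87].
- Following a fast algorithm by a rarely used slow one is standard in average-case complexity; see, e.g., [DF89].
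- The slow path interpolates with derivatives that the receiver never sees. This idea is due to Brakensiek, Chen, Putterman, Zhang, and Zheng [BCPZZ26], who used a constant number of derivatives to list decode Reed–Solomon codes in the Hamming metric.
- Turning likelihoods into multiplicities is due to Koetter and Vardy [KV03].
- The root-finding step is Kopparty's [Kop15].

Here the number of derivatives grows with $N$, and a count of integer partitions gives the entropy threshold that the exponent requires.

### 1.1. Organization of the Paper

Section 2 states the main theorem. Section 3 prepares the inner code. Section 4 builds the slow path. Section 5 assembles the code, Section 6 bounds its error probability and running time, and Section 7 draws the consequences.

## 2. Problem Setup and Main Theorem

Fix a discrete memoryless channel (DMC) $W\colon\mathcal X\to\mathcal Y$ with capacity $C>0$. Rates are in nats. Messages are uniformly distributed, and $P_{\mathrm e}$ denotes the block error probability.

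**Definition 2.1.** Gallager's functions are
$$E_0(\rho,Q)=-\ln\sum_y\Bigl(\sum_xQ(x)W(y\mid x)^{1/(1+\rho)}\Bigr)^{1+\rho},$$
$$E_{\mathrm r}(R)=\max_{0\le\rho\le1}\max_Q\,\bigl(E_0(\rho,Q)-\rho R\bigr).$$
The cutoff rate is $R_0=\max_QE_0(1,Q)$, which is positive.

We use the standard facts that $E_0(\rho,Q)$ is concave in $\rho$, vanishes at $\rho=0$, and is at most $\rho\ln|\mathcal X|$ [Gal65].

Time is counted on a random access machine with words of $\Theta(\log N)$ bits. The machine also has a sequential work tape, which only the slow path uses. Each code below is described by $O(N)$ words, lookup tables included.

Throughout,
$$\lambda=\frac{\ln\ln N}{\ln N},$$
and implied constants depend only on $W$ unless stated otherwise.

**Theorem 2.2 (Main theorem).** *There are constants $K$ and $N_0$, depending only on $W$, with the following property. For every $N\ge N_0$ and every $R>0$ with $E_{\mathrm r}(R)\ge K\lambda$, there is a code of block length $N$ and rate at least $R$, with deterministic encoder and decoder, such that:*

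1. $P_{\mathrm e}\le\exp\bigl(-N(E_{\mathrm r}(R)-K\lambda)\bigr)$;
2. *encoding takes at most $KN$ steps;*
3. *the decoding time $\tau$ never exceeds $\exp(KN/\ln^3N)$, and*
$$\Pr\{\tau>KN\}\le\exp\bigl(-N/(K\ln^2N)\bigr).$$

*In particular, $\mathbb E[\tau]=O(N)$. More generally, $\mathbb E[\tau^j]=O_j(N^j)$ for every fixed $j\ge1$.*

## 3. Inner Code

The inner code serves both paths. The fast path needs reliable hard decisions, and the slow path needs weights with a bounded negative moment. One application of Gallager's bound gives both.

**Lemma 3.1 (Hard and soft outputs).** *Let $0<\rho\le1$, and suppose that*
$$\Gamma:=M^\rho e^{-nE_0(\rho,Q)}\le1.$$
*There are codewords $x(0),\dots,x(M-1)\in\mathcal X^n$ and weights $P(a\mid y)$, each zero or a power of $1/2$, such that $\sum_aP(a\mid y)\le1$ for all $y\in\mathcal Y^n$ and the following holds. If $A$ is uniform and $Y$ is the channel output for the input $x(A)$, then maximum-likelihood decoding errs with probability at most $\Gamma$, and*
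$$\mathbb E\bigl[P(A\mid Y)^{-\rho}\bigr]\le4.$$

*Proof.* Put
$$\Xi=\sum_{a\ne A}\Bigl(\frac{W^n(Y\mid x(a))}{W^n(Y\mid x(A))}\Bigr)^{1/(1+\rho)}.$$
Draw the codewords independently from $Q^n$. Condition on $A$, $x(A)$, and $Y$, and apply Jensen's inequality to the other codewords. This gives
$$\mathbb E[\Xi^\rho]\le M^\rho\sum_y\Bigl(\sum_xQ^n(x)W^n(y\mid x)^{1/(1+\rho)}\Bigr)^{1+\rho}=\Gamma.$$
Fix a codebook with $\mathbb E[\Xi^\rho]\le\Gamma$. A decoding error forces $\Xi\ge1$, so it has probability at most $\Gamma$.

Let $P_0(\cdot\mid y)$ be the probability vector proportional to $W^n(y\mid x(\cdot))^{1/(1+\rho)}$, or zero if all these numbers vanish. Obtain $P$ by rounding its nonzero entries down to powers of $1/2$. Since $P_0(A\mid Y)=1/(1+\Xi)$,
$$P(A\mid Y)^{-\rho}\le2(1+\Xi)^\rho\le2(1+\Xi^\rho).$$
Taking expectations finishes the proof. ∎

## 4. Soft Decoding of Reed–Solomon Codes

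Let $q$ be a prime, let $\alpha_1,\dots,\alpha_m\in\mathbb F_q$ be distinct, and let $1\le k\le m$. The corresponding Reed–Solomon code has $(m-k)\ln q$ nats of redundancy. The next theorem uses all but $O(m\ln\ln q)$ of them when $s=q/\operatorname{polylog}q$.

**Theorem 4.1 (Slow path).** *Let $s\ge2$ be an integer, put $D=\lceil s\ln(4s)\rceil$, and assume $4s+D\le q$. Let $P_1,\dots,P_m\colon\mathbb F_q\to[0,1]$ be rational weights of bit length $q^{O(1)}$, with $\sum_uP_i(u)\le1$ for each $i$. In time $q^{O(D)}$, one can produce a list containing every $f\in\mathbb F_q[X]$ of degree less than $k$ such that*
$$\sum_{i=1}^m\ln\frac1{P_i(f(\alpha_i))}\le(m-k)\ln s-8m.\tag{4.1}$$

We count partitions, use the count to find a differential equation for $f$, and then solve the equation.

### 4.1. Counting Partitions

Let $p(w)$ be the number of integer partitions of size *at most* $w$, including the empty partition. Set $p(w)=0$ for $w<0$.

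**Lemma 4.2 (A weight of controlled growth).** *There is an integer $\omega\ge0$ such that:*

1. $p(\omega+j)\le p(\omega)e^{j/s}$ *for every integer $j$;*
2. $p(\omega)\le e^{8s}$;
3. *at least $p(\omega)/2$ partitions of size at most $\omega$ have at most $D$ parts, each at most $D$.*

*Proof.* For $\theta>0$, Euler's product gives
$$p(w)e^{-\theta w}\le\prod_{j\ge1}\frac1{1-e^{-\theta j}}=\exp\sum_{l\ge1}\frac1{l(e^{\theta l}-1)}\le\exp\frac{\pi^2}{6\theta}.$$
With $\theta=1/(2s)$, we obtain $p(w)\le\exp(w/(2s)+4s)$. Hence $p(w)e^{-w/s}$ attains a maximum. Let $\omega$ be a maximizer. This proves the first claim.

Comparison with $w=0$ gives $p(\omega)\ge e^{\omega/s}$. Therefore $\omega/(2s)\le4s$, which proves the second claim.

Exactly $p(\omega-j)$ partitions of size at most $\omega$ contain a part equal to $j$. So the number that contain a part larger than $D$ is at most
$$\sum_{j>D}p(\omega-j)\le p(\omega)\sum_{j>D}e^{-j/s}\le p(\omega)\,s\,e^{-D/s}\le p(\omega)/4.$$
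By transposing Young diagrams, the same bound holds for partitions with more than $D$ parts. This proves the third claim. ∎

### 4.2. Interpolation

The Hasse derivatives of $f$ are defined by $f(X+T)=\sum_jf^{[j]}(X)T^j$. For a polynomial $\Phi\in\mathbb F_q[X,F_0,\dots,F_D]$, write
$$\Phi[f]=\Phi\bigl(X,f,f^{[1]},\dots,f^{[D]}\bigr)\in\mathbb F_q[X].$$

Let $\mathcal V$ be the span of the monomials
$$X^aF_0^bF_{\nu_1}\cdots F_{\nu_l},\qquad 0\le a<3ms,\quad0\le b<s,$$
where $\nu=(\nu_1,\dots,\nu_l)$ ranges over the partitions in the third claim of Lemma 4.2. Then
$$\dim\mathcal V\ge\tfrac32ms^2p(\omega).\tag{4.2}$$
For $\Phi\in\mathcal V$ and $\deg f<k$, we also have
$$\deg\Phi[f]<3ms+(s+D)k.\tag{4.3}$$

**Lemma 4.3 (From weights to a differential equation).** *In time $e^{O(s)}q^{O(1)}$, one can find a nonzero $\Phi\in\mathcal V$ such that $\Phi[f]=0$ for every $f$ of degree less than $k$ satisfying (4.1).*

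*Proof.* (Select multiplicities.) If $P_i(u)=0$, set $\mu_{i,u}=0$. Otherwise choose an integer between $s\ln(sP_i(u))-2$ and $s\ln(sP_i(u))$, and let $\mu_{i,u}$ be its positive part.

(Impose constraints.) For each pair $(i,u)$, substitute
$$X=\alpha_i+T,\qquad F_0=u+\sum_{l\ge1}c_lT^l,\qquad F_j=\sum_{l\ge j}\binom ljc_lT^{l-j}\quad(1\le j\le D),$$
where $c_1,c_2,\dots$ are indeterminates. Require the image of $\Phi$ to be divisible by $T^{\mu_{i,u}}$. These are homogeneous linear conditions on $\Phi$.

(Count constraints.) Grade the terms by giving $c_l$ degree $l$ and $T$ degree $-1$. The image of $F_j$ is homogeneous of degree $j$, including when $j=0$. The terms in the image of $X$ have degree at most $0$. Thus every term in the image of $\Phi$ has degree at most $\omega$.

It follows that the coefficient of $T^h$ involves only monomials in the $c_l$ that correspond to partitions of size at most $\omega+h$. Its vanishing imposes at most $p(\omega+h)$ conditions. When $\mu=\mu_{i,u}$ is positive, the pair $(i,u)$ therefore imposes at most
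$$\sum_{h=0}^{\mu-1}p(\omega+h)\le p(\omega)\sum_{h=0}^{\mu-1}e^{h/s}\le p(\omega)\,s\,e^{\mu/s}\le p(\omega)\,s^2P_i(u)$$
conditions. The first inequality is Lemma 4.2. The second uses $e^{1/s}-1\ge1/s$. The third is the choice of $\mu$.

Summing over $i$ and $u$ gives at most $ms^2p(\omega)$ conditions. By (4.2), a nonzero solution $\Phi$ exists. The system has size $e^{O(s)}q^{O(1)}$, and it can be written down and solved in time polynomial in that bound.

(Count zeros.) Let $f$ satisfy (4.1). Specializing $u=f(\alpha_i)$ and $c_l=f^{[l]}(\alpha_i)$ shows that $\Phi[f]$ vanishes at $\alpha_i$ to order at least $\mu_{i,f(\alpha_i)}$. These orders sum to at least
$$s\sum_{i=1}^m\ln\bigl(sP_i(f(\alpha_i))\bigr)-2m\ge s(k\ln s+8m)-2m\ge sk\ln s+7sm.$$
On the other hand, $D\le s\ln s+3s$ and $k\le m$. So (4.3) gives $\deg\Phi[f]<sk\ln s+7sm$. Hence $\Phi[f]=0$. ∎

### 4.3. Root Finding

The next argument is from [Kop15]. It is included to make the dependence on $D$ visible.

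**Lemma 4.4 (From a differential equation to a list).** *Given a nonzero $\Phi\in\mathcal V$, all $f\in\mathbb F_q[X]$ of degree less than $k$ with $\Phi[f]=0$ can be listed in time $q^{O(D)}$.*

*Proof.* Set $\Phi_0=\Phi$. If $\Phi_l$ involves some variable $F_j$, take the largest such $j$ and set $\Phi_{l+1}=\partial\Phi_l/\partial F_j$. This derivative is nonzero because the degree in $F_j$ is less than the characteristic $q$. After at most $s+D$ steps, we reach a nonzero polynomial in $X$ alone.

Thus, for every solution $f$, there is an $l$ with $\Phi_l[f]=0$ and $\Phi_{l+1}[f]\ne0$. Let $j$ be the index used at that step. The bound (4.3) also holds for $\Phi_{l+1}[f]$, and its right-hand side is at most $(4s+D)m\le q^2$. So some $\xi\in\mathbb F_{q^2}$ satisfies $\Phi_{l+1}[f](\xi)\ne0$.

Write $f(\xi+T)=\sum_hc_hT^h$. For $h\ge1$, the coefficient of $T^h$ in $\Phi_l[f](\xi+T)$ equals
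$$\binom{j+h}{j}\,\Phi_{l+1}[f](\xi)\,c_{j+h}+\bigl(\text{a polynomial in }c_0,\dots,c_{j+h-1}\bigr).$$
The value $\Phi_{l+1}[f](\xi)$ depends only on $\xi$ and $c_0,\dots,c_j$. The binomial coefficient is nonzero when $j+h<k\le q$. Since the displayed expression vanishes, $c_0,\dots,c_j$ determine the remaining coefficients of $f$ one at a time.

Enumerate the $q^{O(D)}$ choices of $l$, $\xi$, and $c_0,\dots,c_j$. Run the recursion whenever its pivot is nonzero, and keep the results that lie in $\mathbb F_q[X]$ and satisfy $\Phi[f]=0$. Each trial costs $e^{O(s)}q^{O(1)}$ steps. ∎

Since $s\le D$, Lemmas 4.3 and 4.4 prove Theorem 4.1.

## 5. The Code and Its Two Decoders

From now on, $N$ is large in terms of $W$ alone.

### 5.1. Parameters

Set
$$\kappa=\Bigl\lceil2+\frac{4\ln|\mathcal Y|}{R_0}\Bigr\rceil,\qquad\eta=2\kappa\lambda\ln|\mathcal X|.$$
We take $K$ large enough that the hypothesis of Theorem 2.2 implies $E_{\mathrm r}(R)\ge2\eta$. Let $(\rho,Q)$ attain $E_{\mathrm r}(R)$. Then $\rho>0$, and we define the inner rate $r$ by
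$$\rho r=E_0(\rho,Q)-\eta.$$
This choice makes the inner code reliable while giving up only $\eta$ in the exponent:
$$r-R\ge\rho(r-R)=E_{\mathrm r}(R)-\eta\ge\eta.\tag{5.1}$$

Because $Q$ maximizes $E_0(\rho,\cdot)$, concavity gives $E_0(\rho,Q)\ge\rho R_0$. Also $E_0(\rho,Q)\ge2\eta$. Therefore
$$R_0/2\le r\le\ln|\mathcal X|.$$

Pick a prime $q$ with $N\le q\le2N$, and put
$$M=\lceil q^{1/\kappa}\rceil,\qquad n=\Bigl\lceil\frac{\ln M}r\Bigr\rceil,\qquad m=\Bigl\lfloor\frac N{\kappa n}\Bigr\rfloor,\qquad k=\Bigl\lceil\frac{NR}{\ln q}\Bigr\rceil,$$
$$t=\Bigl\lfloor\frac m{\ln N}\Bigr\rfloor,\qquad s=\Bigl\lfloor\frac N{\ln^5N}\Bigr\rfloor.$$

Then $q\le M^\kappa\le2q$ and $\kappa nr=\ln q+O(1)$. Hence $m=\Theta(N/\ln N)$, and
$$(m-k)\ln q\ge N(r-R)-O(N/\ln N).\tag{5.2}$$
By (5.1), the right-hand side is $\Omega(N\lambda)$, whereas $t\ln q=O(N/\ln N)$. So $2t\le m-k$. Finally, $D=O(N/\ln^4N)$, so the hypothesis $4s+D\le q$ of Theorem 4.1 holds.

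Apply Lemma 3.1 with these $M$ and $n$. Since $M\le e^{nr}$ and $n\ge\ln N/(\kappa\ln|\mathcal X|)$,
$$\Gamma\le e^{-n\eta}\le1/\ln^2N.$$
The inner maximum-likelihood decisions and weights fit in tables of
$$O(M|\mathcal Y|^n)=O\bigl(M^{1+2\ln|\mathcal Y|/R_0}\bigr)=O(\sqrt N)$$
words, each weight being stored by its exponent.

### 5.2. Sending One Field Element

Identify $a\in\mathbb F_q$ with an integer in $[0,q)$, write it with $\kappa$ digits in base $M$, and send each digit with the inner code. From the output $y\in\mathcal Y^{\kappa n}$, the receiver obtains two things:

- a *hard decision* $\hat a$, by decoding each digit and reducing the resulting integer modulo $q$;
- a *weight* $P(a\mid y)$ for every $a\in\mathbb F_q$, namely the product of the weights of its digits.

These weights sum to at most $1$. The uniform distribution on $\mathbb F_q$ is pointwise at most twice the uniform distribution on all $M^\kappa$ digit strings. Hence, for uniform $A\in\mathbb F_q$,
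$$\Pr\{\hat A\ne A\}\le\frac{2\kappa}{\ln^2N},\qquad\mathbb E\bigl[P(A\mid Y)^{-\rho}\bigr]\le Z:=2\cdot4^\kappa.\tag{5.3}$$

### 5.3. Encoder and Decoder

Let $\alpha_i=\gamma^{i-1}$, where $\gamma$ generates $\mathbb F_q^\times$. The code is specified by multipliers $v_1,\dots,v_m\in\mathbb F_q^\times$ and shifts $w_1,\dots,w_m\in\mathbb F_q$.

**Encoder.** A message is a polynomial $f$ of degree less than $k$. Send the symbols
$$a_i(f)=v_if(\alpha_i)+w_i,\qquad i=1,\dots,m,$$
as in Section 5.2, and pad to length $N$. The rate is $k\ln q/N\ge R$.

Let $Y_i$ be the output for the $i$th symbol, and $\hat A_i$ its hard decision.

**Fast path.** If some message $f$ has $a_i(f)=\hat A_i$ for all but at most $t$ indices, output it. There is at most one such message because $2t\le m-k$.

**Slow path.** Otherwise, run Theorem 4.1 with $P_i(u)=P(v_iu+w_i\mid Y_i)$. Output a listed message that minimizes
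$$\Lambda(f)=\sum_{i=1}^m\ln\frac1{P(a_i(f)\mid Y_i)},$$
or an arbitrary message if the list is empty.

**Lemma 5.1 (Cost of each path).** *The encoder and the fast path take $O(N)$ steps. The slow path takes $\exp(O(N/\ln^3N))$ steps.*

*Proof.* Inner encoding and hard decisions are table lookups, costing $O(N)$ in total.

Polynomials of degree $O(d)$ over $\mathbb F_q$, with $d\le N$, are multiplied in $O(d\log d)$ word operations by the fast Fourier transform. Evaluation and interpolation on a geometric progression cost a constant number of such multiplications [BS05]. So outer encoding costs $O(m\log m)=O(N)$.

The fast path is syndrome decoding of the word $((\hat A_i-w_i)/v_i)_i$ up to $t$ errors. Computing $2t$ syndromes is an evaluation on a geometric progression. The fast Euclidean algorithm solves the key equation in $O(t\log^2N)$ steps [Jus76]. Locating the errors, computing their values, and interpolating and checking the corrected word take a constant number of further evaluations and interpolations, together with $O(m)$ field inversions. The total is
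$$O(m\log N+t\log^2N)=O(N).$$

The slow path costs $q^{O(D)}=\exp(O(N/\ln^3N))$. ∎

## 6. Error Probability and Running Time

Choose all $v_i$ and $w_i$ independently and uniformly. Fix the transmitted message $f^\star$ and write $A_i=a_i(f^\star)$.

Because of the shifts, the symbols $A_i$ are independent and uniform whatever the multipliers are. Thus the pairs $(A_i,Y_i)$ are i.i.d., satisfy (5.3), and are jointly independent of $v=(v_1,\dots,v_m)$. In particular,
$$\mathbb E\bigl[e^{\rho\Lambda(f^\star)}\bigr]\le Z^m.\tag{6.1}$$

Every wrong message has the form $f^\star+g$ with $g\ne0$ and $\deg g<k$. Its symbols are
$$a_i(f^\star+g)=A_i+v_ig(\alpha_i).$$
We use the following count twice.

**Lemma 6.1 (Prescribed support).** *Let $S\subseteq J\subseteq\{1,\dots,m\}$ with $|J|\ge k$. At most $(q-1)^{|S|+k-|J|}$ nonzero polynomials $g$ of degree less than $k$ satisfy $\{i\in J:g(\alpha_i)\ne0\}=S$.*

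*Proof.* Put $z=|J|-|S|$. If $z\ge k$, there are none. Otherwise $g$ is determined by its $z$ prescribed zeros and its nonzero values at any fixed $k-z$ indices of $S$. ∎

### 6.1. The Fast Path

**Lemma 6.2 (The slow path is rare).** *The slow path is called with probability at most $e^{-m/\ln N}$.*

*Proof.* It is called only if more than $t$ hard decisions are wrong. By (5.3) and $t+1>m/\ln N$, this has probability at most
$$\binom m{t+1}\Bigl(\frac{2\kappa}{\ln^2N}\Bigr)^{t+1}\le\Bigl(\frac{2e\kappa}{\ln N}\Bigr)^{t+1}\le e^{-m/\ln N}.\qquad∎$$

That probability is far larger than our target error probability. We therefore need a separate bound on the event that the fast path accepts a wrong message.

**Lemma 6.3 (The fast path is safe).** *The fast path outputs a wrong message with probability at most $2^m(q-1)^{-(m-k-t)}$.*

*Proof.* Condition on all $A_i$ and $Y_i$. If $f^\star+g$ is accepted, there is a set $J$ of size $m-t$ on which
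$$v_ig(\alpha_i)=\hat A_i-A_i.$$
Fix $J$, and let $S=\{i\in J:\hat A_i\ne A_i\}$. The support of $g$ within $J$ must be $S$. For each such $g$, the equations hold with probability $(q-1)^{-|S|}$ over $v$.

By Lemma 6.1, the total probability for this $J$ is at most $(q-1)^{k-(m-t)}$. There are at most $2^m$ choices of $J$. ∎

### 6.2. The Slow Path

Let $B=(m-k)\ln s-8m$ be the threshold in (4.1). The next two lemmas are not conditioned on the slow path being called.

**Lemma 6.4 (The true message meets the threshold).** $\Pr\{\Lambda(f^\star)>B\}\le e^{-\rho B}Z^m$.

*Proof.* Apply Markov's inequality to (6.1). ∎

**Lemma 6.5 (The true message wins).** *The probability that some $f\ne f^\star$ has $\Lambda(f)\le\Lambda(f^\star)$ is at most $(q-1)^{-\rho(m-k)}Z^m$.*

*Proof.* The event forces
$$\Sigma:=\sum_{f\ne f^\star}e^{\Lambda(f^\star)-\Lambda(f)}\ge1.$$
Condition on all $A_i$ and $Y_i$, and put $b_i=P(A_i\mid Y_i)$, which is positive almost surely.

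If $g(\alpha_i)\ne0$, then $A_i+v_ig(\alpha_i)$ is uniform over the $q-1$ symbols other than $A_i$. Its expected weight is at most $(1-b_i)/(q-1)$. Group the polynomials $g$ by their supports and apply Lemma 6.1 with $J=\{1,\dots,m\}$:
$$\begin{aligned}
\mathbb E_v[\Sigma]
&\le\sum_{S\subseteq\{1,\dots,m\}}(q-1)^{|S|+k-m}\prod_{i\in S}\frac{1-b_i}{(q-1)b_i}\\
&=(q-1)^{k-m}\prod_{i=1}^m\Bigl(1+\frac{1-b_i}{b_i}\Bigr)\\
&=(q-1)^{k-m}e^{\Lambda(f^\star)}.
\end{aligned}$$

By Markov's and Jensen's inequalities, the conditional probability of $\Sigma\ge1$ is at most $(\mathbb E_v[\Sigma])^\rho$. Average this bound using (6.1). ∎

### 6.3. Proof of the Main Theorem

(Combine the error events.) If none of the events in Lemmas 6.3–6.5 occurs, the decoder is correct. Indeed, either the fast path outputs $f^\star$, or the slow path lists $f^\star$ and finds it to be the unique minimizer of $\Lambda$.

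(Evaluate the exponents.) Recall that $m=O(N/\ln N)$, $t\ln q=O(m)$, and $\ln s=\ln q-O(\ln\ln N)$. By (5.2), each of
$$(m-k-t)\ln(q-1),\qquad B,\qquad(m-k)\ln(q-1)$$
is at least $N(r-R)-O(N\lambda)$. The factors $2^m$ and $Z^m$ are $\exp(O(N/\ln N))$. By (5.1), the error probability averaged over $(v,w)$ is therefore at most
$$\exp\bigl(-N\rho(r-R)+O(N\lambda)\bigr)=\exp\bigl(-NE_{\mathrm r}(R)+O(N\lambda)\bigr).$$

(Fix the code.) This bound and Lemma 6.2 hold for every $f^\star$, and hence for a uniform message. By Markov's inequality, at least half of the choices of $(v,w)$ satisfy both bounds up to a factor of $4$. Fix one such choice.

This gives the first claim of Theorem 2.2. Lemma 5.1, Lemma 6.2, and $m/\ln N=\Theta(N/\ln^2N)$ give the second and third claims.

(Bound the moments.) For every fixed $j$,
$$\mathbb E[\tau^j]\le(KN)^j+\exp\Bigl(\frac{jKN}{\ln^3N}-\frac N{K\ln^2N}\Bigr)=(KN)^j+o(1).\qquad∎$$

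## 7. Consequences

For fixed $R<C$, the exponent $E_{\mathrm r}(R)$ is positive, so Theorem 2.2 applies for all large $N$. Above the critical rate, $E_{\mathrm r}(R)$ equals the sphere-packing exponent, which no sequence of codes can exceed [SGB67].

**Corollary 7.1 (Optimal reliability in linear average time).** *Over any DMC and at any rate $0<R<C$, there are codes with linear encoding time, linear expected decoding time, and*
$$\liminf_{N\to\infty}\frac{-\ln P_{\mathrm e}}N\ge E_{\mathrm r}(R).$$
*Between the critical rate and capacity, this is the largest exponent attainable by block codes of any complexity.*

Theorem 2.2 is uniform in $R$, so the rate may also approach capacity. Let $V$ be the least variance of the information density among capacity-achieving input distributions.

**Corollary 7.2 (Exact second moment).** *Assume $V>0$. Let $\delta_N>0$ satisfy $\delta_N\to0$ and $\delta_N^2/\lambda\to\infty$. There are codes of rate at least $C-\delta_N$, with linear encoding time and linear expected decoding time, such that*
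$$\frac{-\ln P_{\mathrm e}}{N\delta_N^2}\longrightarrow\frac1{2V}.$$

*Proof.* For a capacity-achieving $Q$ that attains $V$, Taylor expansion gives
$$E_0(\rho,Q)=\rho C-\rho^2V/2+O(\rho^3).$$
Taking $\rho=\delta_N/V$ yields $E_{\mathrm r}(C-\delta_N)\ge\delta_N^2/(2V)-O(\delta_N^3)$. Since $\lambda=o(\delta_N^2)$, Theorem 2.2 shows that the lower limit is at least $1/(2V)$.

The moderate deviation converse [AW14, PV10] states that, when $\delta_N\to0$ and $N\delta_N^2\to\infty$, the upper limit is at most $1/(2V)$ for all codes of rate at least $C-\delta_N$. ∎

The following table compares the results at a fixed rate below capacity. Here $E_{\mathrm{BZ}}$ is the Blokh–Zyablov exponent.

| Code | $-\ln P_{\mathrm e}$ guaranteed | Decoding time |
|---|---|---|
| Random [Gal65] | $NE_{\mathrm r}$ | exponential |
| Concatenated, maximum likelihood [Tho87] | $N(E_{\mathrm r}-o(1))$ | exponential |
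| Multilevel concatenated [BZ82, WL09] | $N(E_{\mathrm{BZ}}-\varepsilon)$ | $O_\varepsilon(N)$, worst case |
| Polar [Wan21] | $N^\pi$, any $\pi<1$ | $O(N\log N)$, worst case |
| Pruned polar [Wan21] | $\operatorname{polylog}N$ | $O(N\log\log N)$, worst case |
| Theorem 2.2 | $N(E_{\mathrm r}-o(1))$ | $O(N)$, expected |

Two limits of the result should be stated. First, the linear bound on decoding holds in expectation and with overwhelming probability, while the worst-case bound is only subexponential. This paper does not attain $E_{\mathrm r}$ in worst-case polynomial time. Second, Corollary 7.2 needs a gap much larger than $\sqrt{\ln\ln N/\ln N}$. It does not cover the polynomially small gaps treated in [Wan21].
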